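# Solid groups and solid anima

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Clausen–Scholze theory of solid abelian groups to non-abelian groups and to homotopy types with arbitrary fundamental group. Call a light condensed anima *solid* if it is invariant under the unit interval. Call a light condensed group *solid* if its linearly ordered null families have unique products. We prove that a connected condensed anima is solid exactly when its homotopy groups are, and that this recovers the usual notion for abelian groups and spectra. The main theorem says that the solidified suspension of a profinite set is aspherical. Consequently, pointed connected solid anima are the animation of the category of solid groups. The theory contains all discrete homotopy types and all $p$-adic Lie groups. On nilpotent objects it agrees with the homological solidification of Carmeli and Kaminski.

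## 1. Introduction

Throughout, *condensed* means light condensed, and profinite sets are metrizable. Topological spaces, such as $I=[0,1]$, are regarded as condensed sets. A condensed anima is *static* if it is a condensed set, and *connected* if its sheaf $\pi_0$ is a point. Thus $I$ is static and is not connected in this sense. We write $X^K$ and $X^K_*$ for the unpointed and pointed internal mapping objects.

### Previous results

Clausen and Scholze proved the following structure theorem ([CS, Theorem 5.8]; see [RC, §3] for the light version). Solid abelian groups are closed under limits, colimits and extensions, and have the compact projective generator $\prod_{\mathbb N}\mathbb Z$. The derived solidification of $\mathbb Z[S]$ is static for every profinite set $S$. The derived category of solid abelian groups is the category of condensed complexes with solid homology. The theory extends to spectra [A].

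The best unstable result I know is due to Carmeli and Kaminski [CK]. They localize condensed anima at solid integral homology, obtaining a functor $L_H$. They show that a *nilpotent* connected object is local exactly when its higher homotopy groups are solid and its fundamental group has a central series with solid factors. They also compute $L_H$ on simply connected objects by a spectral sequence.

A homological localization cannot handle general fundamental groups. For example, $L_H$ sends the classifying space of every acyclic discrete group to a point. Other non-abelian completions in use are the pro-discrete shape [Mai], and the Noohi completion and quasiseparated quotient of a condensed group [H+]. I know of no earlier non-abelian version of the Clausen–Scholze structure theorem. This paper proves one.

### Definitions

**Definition 1.1.** A condensed anima $X$ is *solid* if $X\to X^I$ is an equivalence. We write $L$ for the localization onto solid anima.

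Let $A\subset\mathbb R$ be a pointed profinite subset. A *gap* of $A$ is a pair $u<v$ in $A$ with no point of $A$ between them. Let $E_A\subset A\times A$ be the union of the diagonal and the gaps. It is closed, and the gaps are isolated in it. The pointed quotient $\operatorname{Gap}_A=E_A/A$ is finite or homeomorphic to $\mathbb N_\infty=\mathbb N\cup\{\infty\}$, pointed at $\infty$.

**Definition 1.2.** A condensed group $G$ is *$A$-complete* if
$$d_A\colon G^A_*\longrightarrow G^{\operatorname{Gap}_A}_*,\qquad (d_Af)(u,v)=f(u)^{-1}f(v),$$
is an isomorphism of condensed sets. It is *solid* if it is $A$-complete for every $A$.

The condition does not depend on the base point of $A$. It says that a null family indexed by the gaps has a unique continuous system of partial products. Take $A=\mathbb N_\infty$, embedded as an increasing sequence. For abelian $G$, the condition for this $A$ is the Clausen–Scholze definition of solidity in the light setting.

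### Results

**Theorem A.**

1. A pointed connected condensed anima $X$ is solid if and only if $\pi_nX$ is a solid group for every $n\ge1$. In that case $X(S)$ is connected and $\pi_n(X(S))=(\pi_nX)(S)$ for every profinite set $S$.
2. An abelian condensed group is solid if and only if it is solid in the sense of Clausen and Scholze.
3. A condensed spectrum $E$ has solid homotopy groups if and only if $E\to E^I$ is an equivalence.

No hypothesis is made on the action of $\pi_1$. The next theorem is the main result.

**Theorem B.**

1. Solid groups are closed under limits, filtered colimits, extensions, and quotients by solid normal subgroups. Their inclusion into condensed groups has a left adjoint $G\mapsto G^\square$, and $\pi_1LX=(\pi_1X)^\square$ for pointed connected $X$.
2. Let $S=\varprojlim S_i$ be profinite, with $S_i$ finite, and let $F^\square(S)$ be the free solid group on $S$. Then
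$$L(\Sigma S_+)\simeq BF^\square(S).$$
The group $F^\square(S)$ embeds in the limit of free groups $\varprojlim F(S_i)$, as the smallest solid subgroup containing $S$.
3. For all infinite $S$, the groups $F^\square(S)$ are isomorphic to one group $\mathcal F$. It is a compact projective generator of the category of solid groups, and $B\mathcal F$ is the solidification of the Hawaiian earring.
4. The classifying space functor induces an equivalence
$$\operatorname{Ani}(\text{solid groups})\simeq\{\text{pointed connected solid anima}\}.$$
On connected objects, $L$ is the non-abelian left derived functor of $G\mapsto G^\square$, in the sense made explicit in §6.

**Theorem C.**

1. A metrizable topological group is solid if and only if its topology is defined by a complete left-invariant ultrametric.
2. Every discrete anima is solid. For every CW complex $K$, the object $LK$ is the homotopy type of $K$, regarded as a discrete anima.

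Part 1 covers all discrete groups and all metrizable totally disconnected locally compact groups, such as $\mathrm{GL}_n(\mathbb Q_p)$. In particular, $X$ and $LX$ have the same $\mathrm{GL}_n(\mathbb Q_p)$-torsors.

For the last theorem, define $L_H$ in the light setting by the same formula as in [CK].

**Theorem D.** Let $X$ be a pointed connected condensed anima.

1. If $X$ is nilpotent, then $LX\simeq L_HX$.
2. If $\pi_1X$ is solid, then the universal cover of $LX$ is $L_H\widetilde X$, where $\widetilde X$ is the universal cover of $X$.
3. If $X$ is a discrete anima of finite type, then the underlying anima $(L_HX)(*)$ is the Bousfield–Kan completion $\mathbb Z_\infty X$.

Classically $\mathbb Z_\infty$ is not a homology localization, already for $S^1\vee S^1$ [B]. Part 3 shows that on spaces of finite type it becomes one when its condensed structure is retained.

**Scope.** The proofs use lightness, whereas [CK] allows all profinite sets. I make no claim about that larger setting. The restriction to connected objects is also real: $\pi_0$ of a solid anima need not be solid (Example 4.4).

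**Method and credit.** The main new step is Theorem 5.1: the solidification of an inverse limit of trees is static. It is related in spirit to the Curtis–Fort theorem that one-dimensional spaces are aspherical [CF]. Theorem A is an analogue of Morel's description of connected $\mathbb A^1$-local spaces [Mo], and we use the singular construction of [MV]. Localization at the interval appears in light condensed type theory in [CCGM]. Parts 2 and 3 of Theorem A follow quickly from the Clausen–Scholze theory and may be known to experts. Products indexed by linear orders come from the study of the Hawaiian earring [E, CC, Br].

## 2. Preliminaries

Condensed anima are hypersheaves on profinite sets. Equivalences are detected on stalks, by Deligne's theorem. A *compactum* is a compact metrizable space, a *continuum* is a nonempty topologically connected compactum, and a *cover* is a surjection of compacta. We use the following standard facts; see [RC, §2] for background.

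- **(F1)** Covers are effective epimorphisms, and every compactum has a profinite cover. Maps from a compactum commute with filtered colimits of condensed sets. Covers of a point split, so $X(*)$ is connected if $X$ is.
- **(F2)** Let $P'\to P$ be a map of compacta that is bijective over the complement of a closed subset $Q$, and let $Q'$ be the preimage of $Q$. Then $P=P'\sqcup_{Q'}Q$ in condensed anima.
- **(F3)** A nonempty closed subset of a profinite set is a retract.

For (F2), note that $P'\sqcup Q\to P$ is a cover and that $P'\times_PP'$ is the union of the diagonal and $Q'\times_QQ'$. So on each stalk the square is a pushout of sets along an injection.

From the abelian theory [RC, §3] we use that solidification is symmetric monoidal, that a complex is solid exactly when its homology is, and that
$$\mathbb Z[S]^{L\square}=\underline{\operatorname{Hom}}(C(S,\mathbb Z),\mathbb Z),\tag{2.1}$$
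where $C(S,\mathbb Z)$ is a free abelian group.

The functor $L$ is the localization at the projections $S\times I\to S$, for $S$ profinite. Solid anima are closed under limits and under $X\mapsto X^K$. Hence $L$ preserves finite products and inverts $I$-homotopy equivalences. The following lemma is of a standard kind; compare [F].

**Lemma 2.1.** Let $F\to X\to Y$ be a fiber sequence with $Y$ pointed and connected.

1. Subobjects of solid anima are solid, and $L$ preserves connected objects.
2. If $F$ and $Y$ are solid, so is $X$.
3. If $BL\Omega Y$ is solid, then $LY=BL\Omega Y$ and $LF\to LX\to LY$ is a fiber sequence. This applies when $Y$ is solid.

*Proof.* (1) Let $U\to V$ be a monomorphism with $V$ solid. Then $U^I\to V^I\simeq V$ is a monomorphism. So evaluation $U^I\to U$ at $0$ is a monomorphism with a section, hence an equivalence. Applied to the image of a unit map $Z\to LZ$, this shows that the unit is surjective on $\pi_0$.

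(2) The map $X\to X^I$ lies over the connected object $Y\simeq Y^I$. On fibers over the base point it is $F\to F^I$.

(3) Put $\mathcal G=\Omega Y$, so that $X=F_{h\mathcal G}$. Apply $L$ to each term of the bar constructions. This gives a fiber sequence
$$LF\to (LF)_{hL\mathcal G}\to BL\mathcal G$$
receiving a termwise $L$-equivalence from the original one. Its terms are solid by (2). ∎

## 3. Proof of Theorem A

Let $A\subset\mathbb R$ be a pointed profinite subset, put $E=E_A$, and let $s,t\colon E\to A$ be the projections. Define
$$\langle A\rangle=A\sqcup_{E\sqcup_AE}E,$$
using $(s,t)$ and the fold map. A map $\langle A\rangle\to X$ is a map $x\colon A\to X$ together with a homotopy $xs\simeq xt$ on $E$, relative to the diagonal. So $\langle A\rangle$ is the graph with vertex set $A$ and one edge for each gap.

**Lemma 3.1.** We have $L\langle A\rangle=*$. For the Cantor set $C$ we have $\langle C\rangle\simeq I$.

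*Proof.* Let $\widetilde E=\{(u,v,w):(u,v)\in E,\ u\le w\le v\}$. The projection $\widetilde E\to E$ is a homotopy equivalence. The map $w\colon\widetilde E\to[\min A,\max A]$ is bijective outside $A$, and the preimage of $A$ is $E\sqcup_AE$. By (F2),
$$[\min A,\max A]=A\sqcup_{E\sqcup_AE}\widetilde E .$$
This interval maps to $\langle A\rangle$ by an $L$-equivalence, which proves the first claim.

The Cantor function $C\to I$ is a cover that identifies exactly the two ends of each gap. So it induces $\langle C\rangle\to I$. We have $C\times_IC=E\cup E^{\mathrm{op}}$ and $E\cap E^{\mathrm{op}}=C$, and $C\times_IC\times_IC$ is the union of its three partial diagonals. These properties pass to stalks. On each stalk, every fiber of $\langle C\rangle\to I$ is therefore a vertex or a single edge joining two vertices. ∎

For pointed $X$, restriction to the vertices gives a fiber sequence
$$(\Omega X)^{\operatorname{Gap}_A}_*\longrightarrow X^{\langle A\rangle}_*\longrightarrow X^A_*.\tag{3.1}$$
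Its connecting map sends $f\in(\Omega X)^A_*$ to $(u,v)\mapsto f(u)^{-1}f(v)$.

Say that a pointed connected $X$ is *acyclic on* a pointed profinite set $S$ if $X^S_*$ is connected and $\pi_n(X^S_*)\to(\pi_nX)^S_*$ is an isomorphism for all $n\ge1$. This is automatic for finite $S$.

**Lemma 3.2.** Suppose $X$ is acyclic on $A$ and on $\operatorname{Gap}_A$. Then $X\to X^{\langle A\rangle}$ is an equivalence if and only if every $\pi_nX$ is $A$-complete.

*Proof.* Since $X$ is connected, the map is an equivalence exactly when $X_*^{\langle A\rangle}$ is contractible. The base of (3.1) is connected. So this holds exactly when all boundary maps in its long exact sequence are bijective. These are the maps $d_A$ for the groups $\pi_nX$. ∎

The next proof adapts Clausen and Scholze's proof that $\mathbb Z[\mathbb N_\infty]$ is internally projective [RC, Theorem 2.3.3].

**Lemma 3.3.** Let $X$ be pointed and connected. Let $E$ and $T$ be profinite, and let $V\subset E$ be a nonempty closed subset with discrete complement. Given $x,y\colon E\times T\to X$, every homotopy between their restrictions to $V\times T$ extends to $E\times T$ after passing to a cover of $T$.

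*Proof.* We may assume $T$ is nonempty. Choose a profinite cover $S\to E\times T$ and null-homotopies of $x$ and $y$ on $S$. For each of the countably many $e\in E\setminus V$, the fiber $S_e\to T$ is a cover. Replace $T$ by the fiber product of these covers. Then each $S_e\to T$ has a section.

Replace $S$ by the union of these sections and the preimage $S_V$ of $V\times T$. This union is closed because each $S_e$ is open. By (F2),
$$E\times T=S\sqcup_{S_V}(V\times T).$$
The null-homotopies identify the given homotopy, pulled back to $S_V$, with a map $S_V\to\Omega X$. By (F3) this map extends to $S$. Gluing gives the required homotopy. ∎

**Lemma 3.4.** Fix a class of condensed groups containing the trivial group. Let $\mathcal C$ consist of the pointed connected objects whose homotopy groups lie in this class. Let $\Phi$ be one of the functors $X\mapsto X^S_*$ or $X\mapsto X(S)$. If $\Phi X$ is connected for every $X\in\mathcal C$, then $\pi_n\Phi X=\Phi\pi_nX$ for every $X\in\mathcal C$ and $n\ge1$.

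*Proof.* Replacing $X$ by the base component of $\Omega^{n-1}X$, we may assume $n=1$. Both $\widetilde X$ and $\Omega\widetilde X$ lie in $\mathcal C$, so $\Phi\widetilde X$ is simply connected. Applying $\Phi$ to $\widetilde X\to X\to B\pi_1X$ gives
$$\pi_1\Phi X=\pi_1\Phi B\pi_1X=\Phi\pi_1X.\qquad ∎$$

Lemma 3.3 for $(E,V)=(\mathbb N_\infty,\{\infty\})$ says that $X_*^{\mathbb N_\infty}$ is connected. By Lemma 3.4, *every* pointed connected $X$ is acyclic on $\mathbb N_\infty$, and hence on every $\operatorname{Gap}_A$.

**Proposition 3.5.** Let $X$ be pointed and connected, with $\mathbb N_\infty$-complete homotopy groups. For every profinite $S$, the anima $X(S)$ is connected and $\pi_n(X(S))=(\pi_nX)(S)$. In particular, $X$ is acyclic on every pointed profinite set.

*Proof.* By Lemma 3.2, $X\to X^{\langle\mathbb N_\infty\rangle}$ is an equivalence.

Let $f\colon S\to X$, with $S$ nonempty. Choose successively finer finite clopen partitions of $S$, starting with $\{S\}$, with mesh tending to zero. Let $r_n\colon S\to S$ send each piece of the $n$th partition to a chosen point of that piece. Put $r_\infty=\mathrm{id}$. Then $r_nr_{n+1}=r_n$, and $r_n(a)$ is continuous in $(n,a)\in\mathbb N_\infty\times S$.

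Let $E\subset\mathbb N_\infty\times S$ be the image of $\phi(n,a)=(n,r_{n+1}a)$, and let $V=\{\infty\}\times S$. The complement of $V$ in $E$ is discrete. The maps $(n,a)\mapsto f(r_na)$ and $(n,a)\mapsto f(a)$ agree on $V$. By Lemma 3.3 with $T=*$, they are homotopic on $E$ relative to $V$.

Pulling back along $\phi$ gives a homotopy $fr_n\simeq fr_{n+1}$ on $\mathbb N_\infty\times S$, relative to $\{\infty\}\times S$. This is a map $\langle\mathbb N_\infty\rangle\to X^S$ with values $fr_0$ at $0$ and $f$ at $\infty$. Therefore $f$ is homotopic to the constant map $fr_0$. Since $X(*)$ is connected, so is $X(S)$.

Lemma 3.4 now computes the homotopy groups. The last claim follows because $X^S_*(T)$ is the fiber of the split map $X(S\times T)\to X(T)$. ∎

**Proof of Theorem A.** (1) Let $X$ be solid. By Lemma 3.1, $X\simeq X^{\langle A\rangle}$ for every $A$. Lemma 3.2 for $A=\mathbb N_\infty$ shows that Proposition 3.5 applies. Lemma 3.2 then applies to every $A$, so every $\pi_nX$ is solid.

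Conversely, suppose every $\pi_nX$ is solid. Proposition 3.5 and Lemma 3.2 give $X\simeq X^{\langle C\rangle}=X^I$. The description of $X(S)$ is Proposition 3.5.

(2) The case $A=\mathbb N_\infty$ gives one implication. Now let $G$ be solid in the Clausen–Scholze sense. The map $d_A$ is obtained by applying $\underline{\operatorname{Hom}}(-,G)$ to the boundary map
$$\partial\colon\widetilde{\mathbb Z}[\operatorname{Gap}_A]\to\widetilde{\mathbb Z}[A].$$
By (2.1), the solidification of $\partial$ is dual to the map sending a pointed locally constant function $A\to\mathbb Z$ to its finitely supported family of jumps. That map is bijective. Hence $d_A$ is an isomorphism.

(3) Let $X_n$ be the base component of $\Omega^{\infty-n}E$. By Lemma 2.1(1) and the identity $\Omega^{\infty-n}E=\Omega X_{n+1}$, the spectrum $E$ is $I$-invariant exactly when every $X_n$ is solid. Apply (1). ∎

## 4. Closure properties and examples

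**Proposition 4.1.** Let $1\to K\to G\to Q\to1$ be an exact sequence of condensed groups, with $K$ solid. It is exact on sections over every profinite set, and $G$ is solid if and only if $Q$ is.

*Proof.* By Theorem A, every $K$-torsor on a profinite set is trivial. This gives exactness on sections. It also shows that pointed maps to $Q$ lift to pointed maps to $G$. We suppress a profinite parameter below.

The equality $df=df'$ is equivalent to $d(f'f^{-1})=1$. So $d$ is injective exactly when $df=1$ implies $f=1$.

Suppose $G$ is solid. Surjectivity of $d$ for $Q$ follows by lifting. If $df=1$ in $Q$, choose a lift $\tilde f$. Then $d\tilde f=dk$ for some $K$-valued $k$. Hence $\tilde f=k$ and $f=1$.

Suppose $Q$ is solid. If $df=1$ in $G$, then $f$ takes values in $K$, so $f=1$. Given a pointed map $c\colon\operatorname{Gap}_A\to G$, choose $f$ with $df=c$ modulo $K$. The function $f(u)c(u,v)f(v)^{-1}$ takes values in $K$, so it equals $dk$ for some $k$. Then $c=d(kf)$. ∎

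**Proof of Theorem B(1).** The source and target of $d_A$ commute with limits and filtered colimits in $G$. Together with Proposition 4.1, this gives the closure properties. For pointed connected $X$, the group $\pi_1LX$ is solid. For every solid group $G$, the object $BG$ is solid, so
$$\operatorname{Hom}(\pi_1LX,G)=\operatorname{Map}_*(X,BG)=\operatorname{Hom}(\pi_1X,G).$$
Taking $X$ to be a classifying space constructs the left adjoint. ∎

**Proposition 4.2.** Pointed connected solid anima are closed under sifted colimits in pointed presheaves on profinite sets. In particular, they are closed under sifted colimits of condensed anima, and $X\mapsto X(S)$ preserves these colimits.

*Proof.* We first claim that a presheaf $Y$ of pointed connected anima is a solid anima exactly when its homotopy *presheaves* are solid groups. One direction is Theorem A. Conversely, the hypersheafification $Y'$ of such a presheaf has solid homotopy groups, so it is solid. By Theorem A, each $Y(S)\to Y'(S)$ is an equivalence.

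By Proposition 4.1, solid groups are closed under kernels, images and quotients by solid normal subgroups, all computed in presheaves. They are also closed under extensions in presheaves: sheafify the extension, and apply Proposition 4.1 and the five lemma. They are clearly closed under filtered colimits of presheaves.

This handles filtered colimits. For a simplicial object $X_\bullet$, use Quillen's natural first-quadrant spectral sequence [Q]:
$$E^2_{p,q}=\pi_p\bigl(\pi_{q+1}X_\bullet(S)\bigr)\Longrightarrow\pi_{p+q+1}|X_\bullet(S)|.$$
As presheaves in $S$, all its terms are solid groups. Each group in the abutment has a finite filtration by such terms, so it is solid too. Filtered colimits and geometric realizations suffice by [HTT, 5.5.8.17]. ∎

**Remark 4.3.** The center of a solid group $G$ is solid. Indeed, it is the intersection, over all $g\colon S\to G$, of the equalizers of the constant map $G\to G^S$ and its conjugate by $g$. So a nilpotent group is solid exactly when its upper central series has solid factors. This explains the condition on $\pi_1$ in [CK].

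**Example 4.4.** Let $\mathbb Z$ act by translation on its one-point compactification $Y$. Then $X=Y_{h\mathbb Z}$ is solid by Lemma 2.1(2). The inclusion $\mathbb N_\infty\subset Y$ induces a map $\langle\mathbb N_\infty\rangle\to Y/\mathbb Z=\pi_0X$ that separates $0$ from $\infty$. By Lemma 3.1, $\pi_0X$ is not solid.

**Proof of Theorem C(1).** If $G$ is metrizable and solid, then $\mathbb N_\infty$-completeness gives:

$(\dagger)$ Every sequence $(f_n)$ with $f_n^{-1}f_{n+1}\to1$ converges.

Let $(V_k)$ be a decreasing basis of symmetric neighborhoods of $1$. Suppose some neighborhood $V$ contains none of the subgroups generated by the $V_k$. For each $k$, choose a finite word in $V_k$ whose product lies outside $V$. Concatenating these words gives a null sequence whose partial products do not converge, contrary to $(\dagger)$. So $G$ has a decreasing basis of open subgroups. These define a left-invariant ultrametric, which is complete by $(\dagger)$.

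Conversely, suppose $G$ has a complete left-invariant ultrametric. Then $(\dagger)$ holds. The balls $U_k$ of radius $2^{-k}$ about $1$ are open subgroups, and $G=\varprojlim G/U_k$ as a space. By inversion, also $G=\varprojlim U_k\backslash G$.

Point $A$ at its minimum. Let $c\colon T\times\operatorname{Gap}_A\to G$ be continuous and equal to $1$ over the base point. It suffices to show that for each $k$ there is a unique locally constant $\xi\colon T\times A\to U_k\backslash G$ with
$$\xi(b,\min A)=U_k,\qquad \xi(b,v)=\xi(b,u)\,c(b,e)\quad\text{for every gap }e=(u,v).$$
These maps then assemble to the unique solution of $df=c$.

Fix $b\in T$. The set where two solutions agree is a nonempty clopen subset of $A$, containing both or neither end of each gap. It is therefore all of $A$. This proves uniqueness.

For existence, note that each coset has open stabilizer, so it is moved by $c(b,e)$ for only finitely many gaps $e$. Put $\eta_0=U_k$. Let $e_{j+1}$ be the leftmost gap, to the right of $e_j$ if $j>0$, such that $c(b,e_{j+1})$ moves $\eta_j$. Put $\eta_{j+1}=\eta_jc(b,e_{j+1})$.

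If this continued forever, the products $c(b,e_1)\cdots c(b,e_j)$ would converge by $(\dagger)$. Then $\eta_j$ would be eventually constant, which it is not. So the process stops, and the resulting step function is a solution over $b$.

For each of the finitely many $j$, the function $(b',e)\mapsto\eta_jc(b',e)$ is locally constant on the compact space $T\times\operatorname{Gap}_A$. Hence the same step function is a solution for all $b'$ near $b$. ∎

**Proof of Theorem C(2).** Connected discrete anima are solid by Theorems A and C(1). Coproducts of solid anima are solid, since every clopen partition of $S\times I$ comes from $S$. Thus all discrete anima are solid. They are also closed under colimits in condensed anima.

A CW complex is the filtered colimit of its finite subcomplexes as a condensed set. Cell attachments are pushouts by (F2), and $L$ sends disks to points. By induction on dimension and on the number of cells, $LK$ is discrete, and the natural map from the singular complex of $K$ to $(LK)(*)$ is an equivalence. ∎

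## 5. Inverse limits of trees

**Theorem 5.1.** Let $D=\varprojlim D_i$ be the limit of a tower of locally finite trees, regarded as topological spaces, and continuous maps. Then $LD$ is static.

The space $D$ need not be path connected or locally connected. Collapsing its paths gives a condensed set that may contain new paths, so the collapse must be repeated. We show that no step creates higher homotopy.

**Lemma 5.2.** One can choose points $r_K(y)\in K$, for all continua $K\subset D$ and all $y\in D$, with the following properties.

1. If $y\in K$, then $r_K(y)=y$.
2. If $y,y'$ lie in a continuum $J$, then $r_K(y)$ and $r_K(y')$ are equal or both lie in $J$.
3. If a continuum $J$ meets $K$, then $r_K(y)$ and $r_{K\cup J}(y)$ are equal or both lie in $J$.

The maps $r_K$ are not required to be continuous.

*Proof.* In a tree, continua are convex, and we take the nearest-point projection. If $J$ misses $K$, then $r_K$ is constant on $J$. If $J$ meets $K$, then $r_K(J)\subset J$. This proves (2). Property (3) follows from $r_K=r_K\circ r_{K\cup J}$.

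In general, let $p_i\colon D\to D_i$ be the projections, and fix a nonprincipal ultrafilter on the indices. Choose $k_i\in K$ such that $p_i(k_i)$ is the point of $p_i(K)$ nearest to $p_i(y)$. Let $r_K(y)$ be the ultralimit of the $k_i$ in the compact space $K$. It does not depend on the lifts, because $p_j(k_i)$ is determined for $i\ge j$.

In (2) and (3), one of the two alternatives holds in $D_i$ for almost all $i$. It passes to the ultralimit, since $J=\varprojlim p_i(J)$. Property (1) is clear. ∎

Let $q\colon D\to Y$ be an epimorphism of condensed sets. Call a compact relation $R\subset D\times D$ *collapsed* if the two induced maps $R\to Y$ are equal. This can be tested on a cover of $R$. Closed subsets and composites of collapsed relations are therefore collapsed.

Call $q$ *convex* if for every collapsed $R$ there is a collapsed $R'$ with the following property: for each $(y,y')\in R$ there is a continuum $J$ containing $y,y'$ with $J\times J\subset R'$. The identity of $D$ is convex.

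Let $Q$ be a compactum. A *graph* of a map $f\colon Q\to Y$ is a compact subset $Z\subset Q\times D$ that surjects onto $Q$ and on which $f\circ\mathrm{pr}_1=q\circ\mathrm{pr}_2$. Write $Z(x)\subset D$ for its fiber over $x$, and $Z(U)=\bigcup_{x\in U}Z(x)$.

Every $f$ has a graph: lift $f$ to $D$ on a cover of $Q$ and take the image. Conversely, by descent, a compact $Z$ surjecting onto $Q$ is a graph of some map exactly when
$$R_Z=\bigcup_{x\in Q}Z(x)\times Z(x)$$
is collapsed. The map is then unique.

**Lemma 5.3.** Let $q$ be convex. Every graph $Z^0$ of $f\colon Q\to Y$ is contained in a graph $Z$ of $f$ such that $Z(U)$ is a continuum for every continuum $U\subset Q$.

*Proof.* Choose $R'$ for $R=R_{Z^0}$. Let $Z(x)$ be the union of all continua $J$ that meet $Z^0(x)$ and satisfy $J\times J\subset R'$. The pairs $(x,J)$ of this kind form a compact set in the Hausdorff topology, so $Z$ is compact.

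Any two points of $Z^0(x)$ lie in one such $J$. Hence $Z(x)$ is connected and contains $Z^0(x)$. The compactum
$$\{(x,y,y'):y\in Z^0(x),\ y'\in Z(x),\ (y,y')\in R'\}$$
covers $Z$, and on it $f(x)=q(y)=q(y')$. So $Z$ is a graph of $f$. Finally, under a surjection of compacta with connected fibers, preimages of continua are continua. ∎

**Lemma 5.4.** Let $q$ be convex, let $P$ be profinite, and let $M=\partial\Delta^{n+1}$ with $n\ge1$. Every map $f\colon P\times M\to Y$ extends to $P\times\Delta^{n+1}$ after passing to a cover of $P$.

*Proof.* Choose a graph $Z$ of $f$ as in Lemma 5.3, and let $D'\subset D$ be its compact image. Choose a continuous surjection $\gamma\colon I\to M$. For each $(b,x)\in P\times M$, choose a point $z(b,x)\in Z(b,x)$. Define
$$K(b,t)=Z\bigl(\{b\}\times\gamma[0,t]\bigr),\qquad h_b(x,t)=r_{K(b,t)}\bigl(z(b,x)\bigr).$$
The functions $h_b\colon M\times I\to D'$ may be discontinuous. They satisfy
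$$h_b(x,1)\in Z(b,x),\qquad h_b(x,0)\in Z(b,\gamma(0)).\tag{5.1}$$

Let $W_b\subset M\times I\times D'$ be the closure of the set of points $(x,t,h_b(x,t))$. Let $\mathcal K$ be the compactum of nonempty closed subsets of $M\times I\times D'$. Let $P'\subset P\times\mathcal K$ be the closure of $\{(b,W_b):b\in P\}$. Then $P'\to P$ is a cover. The tautological set
$$W=\{((b,N),x,t,y):(b,N)\in P',\ (x,t,y)\in N\}$$
is compact and surjects onto $P'\times M\times I$.

We claim that
$$R_W\subset R_Z\circ R_Z.\tag{5.2}$$
Let $y,y'$ lie in the fiber of $W$ over $((b,N),x,t)$. Choose $b_k\to b$ with $W_{b_k}\to N$. For this one sequence $(b_k)$, there are sequences $(x_k,t_k)$ and $(x'_k,t'_k)$, both tending to $(x,t)$, with
$$h_{b_k}(x_k,t_k)\to y,\qquad h_{b_k}(x'_k,t'_k)\to y'.$$
After passing to a subsequence, $m_k=h_{b_k}(x'_k,t_k)$ converges to some $m\in D'$.

Choose continua $U_k\subset M$ that contain $x_k,x'_k$ and shrink to $x$. By Lemma 5.2(2), the points $h_{b_k}(x_k,t_k)$ and $m_k$ are equal or both lie in $Z(\{b_k\}\times U_k)$. Since $Z$ is closed, either $y=m$ or both lie in $Z(b,x)$.

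Let $I_k$ be the interval between $t_k$ and $t'_k$. Apply Lemma 5.2(3) to $J=Z(\{b_k\}\times\gamma(I_k))$. In the same way, either $m=y'$ or both lie in $Z(b,\gamma(t))$. Since $R_Z$ contains the diagonal of $D'$, this proves (5.2).

Thus $W$ is a graph of a map $g\colon P'\times M\times I\to Y$. By (5.1) and compactness, its fiber over $((b,N),x,1)$ meets $Z(b,x)$. These intersections form a common graph of $g|_{t=1}$ and the pullback of $f$, so these two maps agree. In the same way, $g|_{t=0}$ is the pullback of $f(-,\gamma(0))$, which does not depend on $x$.

By (F2), $g$ factors through the product of $P'$ with the cone on $M$. This is the required extension. ∎

**Proof of Theorem 5.1.** For a condensed set $Y$, let $\operatorname{Sing}Y=|Y^{\Delta^\bullet}|$. Each $Y\to Y^{\Delta^n}$ is an $I$-homotopy equivalence, so $Y\to\operatorname{Sing}Y$ is an $L$-equivalence.

The object $\operatorname{Sing}Y$ is the hypersheafification of the simplicial presheaf
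$$P\longmapsto\operatorname{Hom}(P\times\Delta^\bullet,Y).$$
By descent for finite closed covers, a map into this simplicial set from a subcomplex $\Lambda$ of a simplex is a map $P\times|\Lambda|\to Y$. Topological horns are retracts of simplices, so this is a presheaf of Kan complexes.

Suppose $q\colon D\to Y$ is convex. Lemma 5.4 shows that $\operatorname{Sing}Y$ is static. It is therefore the quotient $Y^+$ of $Y$ by the equivalence relation $\operatorname{im}(Y^I\to Y\times Y)$.

We claim that $D\to Y^+$ is again convex. Let $R$ be collapsed in $Y^+$. Then there are a cover $(u,v)\colon P\to R$ and a map $f\colon P\times I\to Y$ with ends $qu$ and $qv$. Choose a graph of $f$ containing all the points $(b,0,u(b))$ and $(b,1,v(b))$. Enlarge it to a graph $Z$ as in Lemma 5.3.

The continuum $J_b=Z(\{b\}\times I)$ contains $u(b)$ and $v(b)$. The relation $R'=\bigcup_bJ_b\times J_b$ is compact, being the image of $Z\times_PZ$. It is collapsed in $Y^+$, because the composite $P\times I\to Y\to Y^+$ factors through $P$. This proves the claim.

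Starting from $Y_0=D$, we obtain condensed sets $Y_{k+1}=\operatorname{Sing}Y_k$, all $L$-equivalent to $D$. Their colimit $Y_\infty$ is static. By (F1), every map $P\times I\to Y_\infty$ factors through some $Y_k$, and it becomes independent of $I$ in $Y_{k+1}$. So $Y_\infty$ is solid, and $LD=Y_\infty$. ∎

## 6. Free solid groups

**Proof of Theorem B(2).** By part 1, $F^\square(S)=\pi_1L\Sigma S_+$. We may assume $S$ is nonempty. Put $\widehat F=\varprojlim F(S_i)$. It is a limit of discrete groups, so it is solid, and so is $B\widehat F$.

Let $\Theta_i$ be the wedge of topological circles indexed by $S_i$. Then
$$\Theta=\varprojlim\Theta_i=(S\times I)/(S\times\partial I).$$
By (F2), collapsing $I$ gives an $L$-equivalence $\Theta\to\Sigma S_+$.

Let $D_i\to\Theta_i$ be the universal cover, that is, the Cayley tree of $F(S_i)$. Put $D=\varprojlim D_i$. Passing to the limit gives $D\times_\Theta D=\widehat F\times D$. The cover $S\times I\to\Theta$ lifts to $D$, by taking the edges that start at the identity. Hence $D\to\Theta$ is an $\widehat F$-torsor.

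Lemma 2.1(3) now gives a fiber sequence
$$LD\longrightarrow L\Sigma S_+\longrightarrow B\widehat F.$$
Its total space is connected, and its fiber is static by Theorem 5.1. So $\pi_nL\Sigma S_+=0$ for $n\ge2$, and $F^\square(S)\to\widehat F$ is injective. The lifted edges show that this is the canonical map on $S$. By the universal property, $F^\square(S)$ has no proper solid subgroup containing $S$. ∎

**Proof of Theorem B(3).** The group $F^\square(S)$ corepresents $G\mapsto G(S)$. These functors are jointly conservative. They preserve filtered colimits, and they preserve reflexive coequalizers by Proposition 4.1. So the groups $F^\square(S)$ are compact projective generators.

Let $S$ be infinite, and embed $S_+$ as a pointed subset $A\subset\mathbb R$. For solid $G$, the map $d_A$ gives a natural bijection
$$G(S)=\operatorname{Hom}_*(A,G)\cong\operatorname{Hom}_*(\mathbb N_\infty,G).$$
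Thus $F^\square(S)$ is the group $\mathcal F$ corepresenting null sequences. For finite $S$ it is a retract of $\mathcal F$. Finally, $[\min A,\max A]/A$ is the Hawaiian earring, and it is $L$-equivalent to $\Sigma A=\Sigma S_+$. ∎

**Proof of Theorem B(4).** Let $\mathcal S$ be the $\infty$-category of pointed connected solid anima. It is cocomplete, being reflective in pointed connected condensed anima. Let $\mathcal S_0$ be the full subcategory on the objects $L\Sigma S_+$. It is closed under finite coproducts.

The object $L\Sigma S_+$ corepresents $X\mapsto\Omega(X(S))$. These functors are jointly conservative by Theorem A. They preserve sifted colimits by Proposition 4.2, since looping preserves sifted colimits of pointed connected anima.

By [HTT, 5.5.8.22], the colimit-preserving functor $\mathcal P_\Sigma(\mathcal S_0)\to\mathcal S$ is fully faithful. Its right adjoint is conservative, so it is an equivalence. By part 2, $\mathcal S_0$ is the ordinary category of the groups $F^\square(S)$. By part 3, $\mathcal P_\Sigma(\mathcal S_0)$ is therefore the animation of solid groups.

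To describe $L$, write a pointed connected $X$ as $|BG_\bullet|$, where each $G_n$ is the free condensed group on a disjoint union of profinite sets. Such a presentation is obtained by sheafifying a free resolution of the presheaf of simplicial groups $\Omega X$. Each $BG_n$ is a filtered colimit of objects $\Sigma S_+$. Part 2 and Proposition 4.2 give $LBG_n=BG_n^\square$, and then
$$LX\simeq|BG_\bullet^\square|,\qquad \pi_nLX=\pi_{n-1}(G_\bullet^\square).$$
This is the asserted description as a derived functor. ∎

**Remark 6.1.** In contrast with the abelian formula (2.1), $F^\square(S)\ne\varprojlim F(S_i)$ for infinite $S$. Choose distinct points $a_0,a_1,\dots,a_\infty\in S$ with $a_n\to a_\infty$. The sequence $a_0^{\,n}a_na_\infty^{-1}a_0^{-n}$ tends to $1$ in $\varprojlim F(S_i)$. By (F3), there is a continuous map $S\to\mathrm{GL}_2(\mathbb Q_p)$ with
$$a_0\mapsto\begin{pmatrix}p^{-1}&0\\0&1\end{pmatrix},\qquad a_n\mapsto\begin{pmatrix}1&p^n\\0&1\end{pmatrix}\ \ (n\ge1),\qquad a_\infty\mapsto1.$$
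It sends that sequence to a constant sequence different from $1$. So it extends to $F^\square(S)$ but not to $\varprojlim F(S_i)$. A definition of solid groups that copied (2.1) would exclude $\mathrm{GL}_2(\mathbb Q_p)$.

## 7. Comparison with homological solidification

Put $H(X)=\mathbb Z[X]^{L\square}$. The functor $L_H$ is the localization at the maps inverted by $H$. For a solid complex $M$ we have
$$\operatorname{Map}(H(X),M)=\operatorname{Map}(X,\Omega^\infty M).$$
So $\Omega^\infty M$ is $H$-local. It is also solid, by Theorem A(3). Hence every $L$-equivalence is an $H$-equivalence.

**Proof of Theorem D(1) and (2).** For (1), it suffices to show that $LX$ is $H$-local. The Postnikov induction follows [CK].

By Theorem A, a connected solid anima has solid truncations, and it is their limit, as one checks on each profinite set. If it is simply connected, its Postnikov stages are principal fibrations classified by maps to objects $K(A,n)$ with $A$ solid. So simply connected solid anima are $H$-local.

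Let $Y$ be simply connected. Then $L\Omega Y$ is connected and solid, so $BL\Omega Y$ is simply connected and solid by Theorem A. By Lemma 2.1(3), $LY$ is $H$-local, and $L$ preserves fiber sequences with base $Y$.

A truncated nilpotent object is built from a point by finitely many fiber sequences $X'\to X''\to K(A,m)$ with $m\ge2$ [Mat, Lemma A.15]. It follows that $L\tau_{\le n}X$ is $H$-local when $X$ is nilpotent.

The map $LX\to L\tau_{\le n}X$ is an equivalence on $n$-truncations. Indeed, both truncations are solid and have the same maps to $n$-truncated solid anima. Evaluating on profinite sets gives $LX=\varprojlim L\tau_{\le n}X$, which is $H$-local.

For (2), apply Lemma 2.1(3) to $\widetilde X\to X\to B\pi_1X$, and apply (1) to $\widetilde X$. ∎

Write $\gamma_s$ for the terms of the lower central series.

**Lemma 7.1.** Let $F$ be a finitely generated free group, and let $N=\varprojlim F/\gamma_sF$ as a condensed group. Then $BF\to BN$ is an $H$-equivalence.

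*Proof.* First, a map of compacta inducing an isomorphism on integral Čech cohomology is an $H$-equivalence. To see this, let $S_\bullet\to P$ be a profinite hypercover. The complex $C(S_\bullet,\mathbb Z)$ computes the Čech cohomology of $P$ [CS, Theorem 3.2], and $H(P)$ is its derived dual by (2.1).

Put $N_s=F/\gamma_sF$. It is a cocompact lattice in its real Malcev completion $\mathbf N_s$. Let $M_s=\mathbf N_s/N_s$, and put $\mathbf N=\varprojlim\mathbf N_s$ and $M=\varprojlim M_s$. The space $M$ is a compactum. The space $\mathbf N$ is contractible, by scaling in the Lie algebras.

A map from a profinite set to $M$ lifts to each $\mathbf N_s$. The lifts can be made compatible because $N_{s+1}\to N_s$ is surjective. Thus $\mathbf N\to M$ is an $N$-torsor, and Lemma 2.1(3) gives $LM=BN$.

The one-parameter subgroups through the generators of $F$ define a map from a wedge of topological circles to $M$. Its solidification is $BF\to BN$. On Čech cohomology it induces
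$$\varinjlim_sH^*(F/\gamma_sF,\mathbb Z)\longrightarrow H^*(F,\mathbb Z).$$
This is an isomorphism by Bousfield and Kan [BK, III.6 and IV.4–5]. ∎

**Proof of Theorem D(3).** Since $X$ has finite type, $X=|BG_\bullet|$ for a free simplicial group $G_\bullet$ that is finitely generated in each degree [K]. Put
$$X_s=|B(G_\bullet/\gamma_s)|,\qquad \widehat G_\bullet=\varprojlim_sG_\bullet/\gamma_s,\qquad \widehat X=|B\widehat G_\bullet|,$$
where $\widehat G_\bullet$ is a simplicial condensed group. By Lemma 7.1, $X\to\widehat X$ is an $H$-equivalence.

By Theorem A and Proposition 4.2, $\widehat X(S)$ is the classifying space of the simplicial group $C(S,\widehat G_\bullet)$. This group is the limit of the tower of surjections $C(S,G_\bullet/\gamma_s)$, whose classifying spaces are the $X_s(S)$. Hence $\widehat X=\varprojlim X_s$.

Each $X_s$ is discrete and nilpotent, so it is $H$-local by Theorems C(2) and D(1). Therefore
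$$L_HX=\varprojlim_sX_s$$
in condensed anima. Evaluating at a point gives the lower central series model of $\mathbb Z_\infty X$ [BK, IV.4]. ∎
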